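# Exponentially many solutions with prescribed mass for $L^2$-supercritical NLS equations on bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the solutions of
$$-\Delta u+\lambda u=|u|^{p-2}u+g(x,u),\qquad u\in H^1_0(\Omega),\qquad \int_\Omega u^2\,dx=c,$$
where $\Omega\subset\mathbb R^N$ $(N\ge2)$ is an arbitrary bounded domain, $c>0$ is arbitrary, $2+\frac4N<p<2^*$, and $g$ is a perturbation with bounded $u$-derivative that need not be odd. There is an explicit sequence $\mathcal E_k\to\infty$ such that at least $\exp(\kappa\min\{k,k^\gamma/\log k\})$ solutions, counted with multiplicity, have energy within a fixed distance of $\mathcal E_k$. Here $\gamma=\gamma(N,p)>\frac12$, and the bound is $e^{\kappa k}$ when $p<2+\frac4{N-1}$. After adding a generic potential, that many distinct solutions have Morse index exactly $N(k-1)+1$. The proof computes the intersection numbers of two families of sign-changing spike configurations, one arranged along trees and the other on concentric spheres.

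**Key Words:** Normalized solutions; Nonlinear Schrödinger equation; Bounded domains; Morse theory; Configuration spaces.

**2020 Mathematics Subject Classification:** 35J20, 35J61, 35Q55, 58E05.

## 1 Introduction and main results

We study the Dirichlet problem
$$\begin{cases}-\Delta u+\lambda u=|u|^{p-2}u+g(x,u)&\text{in }\Omega,\\ u=0&\text{on }\partial\Omega\end{cases}\tag{1.1}$$
together with the constraint
$$\int_\Omega u^2\,dx=c.\tag{1.2}$$
Here $\Omega\subset\mathbb R^N$ $(N\ge2)$ is a bounded domain, $c>0$ is given, and $\lambda\in\mathbb R$ is part of the unknown. The exponent satisfies $2_*:=2+\frac4N<p<2^*$, where $2^*=\frac{2N}{N-2}$ if $N\ge3$ and $2^*=\infty$ if $N=2$.

Our treatment of (1.1)–(1.2) has four features:

- (i) The mass is arbitrary, and no regularity, symmetry or topology is required of $\Omega$.
- (ii) The nonlinearity need not be odd.
- (iii) The number of solutions obtained is exponential in a power of the Morse index. Genus theory, where it applies, gives one pair for each minimax level.
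- (iv) The proof needs neither a Lyapunov–Schmidt reduction nor a blow-up analysis.

Solutions of (1.1)–(1.2) describe standing waves of nonlinear Schrödinger equations, whose flow conserves the mass. They are the critical points of
$$J(u):=\frac12\int_\Omega|\nabla u|^2-\frac1p\int_\Omega|u|^p-\int_\Omega G(x,u),\qquad G(x,t):=\int_0^tg(x,s)\,ds,$$
on $\mathcal S_c:=\{u\in H_0^1(\Omega):\int_\Omega u^2=c\}$. Since $p>2_*$, the functional is unbounded from below on $\mathcal S_c$. On $\mathbb R^N$, Jeanjean [13] overcame this difficulty by means of dilations, which are not available in a bounded domain.

The theory in bounded domains began with Noris, Tavares and Verzini [18]. Pierotti and Verzini [20] proved that solutions of bounded Morse index have bounded mass. They also reached every mass in rectangles, and in balls when $p<2+\frac4{N-1}$. Concentrating solutions were constructed in [19]. Under Neumann conditions, Chang, Rădulescu and Zhang [7] obtained a mountain pass solution of small mass for general nonlinearities, using Morse index bounds to control the frequency. Their paper is the starting point of the present one.

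On general domains, Song and Zou [24] and Galant and Weth [10] found any given finite number of solutions when the mass is small enough. Soave [23] proved that a ball carries infinitely many radial solutions of every mass, and asked whether a general domain carries even one. None of these results indicates how large the solution set really is. We show that it is far larger than minimax theory suggests.

We assume:

- $(g)$ $g$ and $\partial_tg$ are continuous on $\overline\Omega\times\mathbb R$, and $\partial_tg$ is bounded.

This covers $g=0$, potentials $g=-V(x)t$, and forcing terms $g=g(x)$.

Following Hirata and Tanaka [12], we regard solutions as the critical points of the $C^2$ functional
$$\Phi(\lambda,u):=J(u)+\frac\lambda2\Big(\int_\Omega u^2-c\Big)\qquad\text{on }X:=\mathbb R\times H^1_0(\Omega).$$
The *multiplicity* of an isolated solution $z$ is $\operatorname{mult}(z):=\sum_q\dim C_q(\Phi,z)$, where the $C_q$ are the critical groups with $\mathbb Z_2$ coefficients [6]. For a non-isolated solution we put $\operatorname{mult}(z):=\infty$. A solution is *nondegenerate* if $\Phi''(z)$ is invertible. It then has multiplicity one, and its Morse index for $\Phi$ exceeds its Morse index for $J|_{\mathcal S_c}$ by one.

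Let $w$ be the positive radial solution of $-\Delta w+w=w^{p-1}$ in $H^1(\mathbb R^N)$. Set
$$I(v):=\int_{\mathbb R^N}\Big(\frac12|\nabla v|^2+\frac12v^2-\frac1p|v|^p\Big),\qquad E:=I(w),$$
$$\theta:=\frac p{p-2}-\frac N2\in(0,1),\qquad \gamma:=\frac1{2(1-\theta)}=\frac{p-2}{N(p-2)-4}>\frac12,$$
$$\lambda_k:=\Big(\frac{2\theta Ek}{c}\Big)^{2\gamma},\qquad \mathcal E_k:=\frac{(1-\theta)c}{2\theta}\,\lambda_k .$$

**Theorem 1.1.** *Let $\Omega\subset\mathbb R^N$, $N\ge2$, be a bounded domain. Let $2_*<p<2^*$ and $c>0$, and assume $(g)$. There are $\kappa,C_0>0$ such that, for all large $k$, the set $\Sigma_k$ of solutions of (1.1)–(1.2) with $|J(u)-\mathcal E_k|\le C_0$ satisfies*
$$\sum_{z\in\Sigma_k}\operatorname{mult}(z)\ \ge\ \mathcal N_k:=\exp\Big(\kappa\min\Big\{k,\frac{k^\gamma}{\log k}\Big\}\Big).$$
*If all elements of $\Sigma_k$ are nondegenerate, then at least $\mathcal N_k$ of them have Morse index $N(k-1)+1$ for $J|_{\mathcal S_c}$.*

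**Theorem 1.2.** *Under the same assumptions there is a residual set of $V\in C(\overline\Omega)$ such that, with $g(x,t)-V(x)t$ in place of $g$, all solutions of (1.1)–(1.2) are nondegenerate. For these $V$ and all large $k$, there are at least $\mathcal N_k$ distinct solutions of mass $c$ with Morse index $N(k-1)+1$ and energy $\mathcal E_k+O(1)$.*

**Remark 1.3.** We have $\gamma>1$ exactly when $p<2+\frac4{N-1}$, and then $\mathcal N_k=e^{\kappa k}$ for large $k$. For the cubic equation in dimension three, $\mathcal N_k=e^{\kappa k/\log k}$. In all cases $\mathcal N_k\ge e^{\sqrt k}$ for large $k$.

Since $\mathcal E_{k+1}-\mathcal E_k\to\infty$, the sets $\Sigma_k$ are eventually disjoint. In particular, every mass is attained by infinitely many distinct solutions, with no genericity assumption.

**Remark 1.4.** In the presence of degenerate solutions, the exponential count is a count with multiplicity. We do not claim that $\mathcal N_k$ is optimal. The proof uses the Dirichlet condition in an essential way and does not apply to the Neumann problem of [7].

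The number $\mathcal E_k$ is the energy of $k$ distant copies of $\pm w$, rescaled to total mass $c$. Two nearby spikes lower the energy if they have the same sign and raise it otherwise. These effects can balance at arbitrarily large distances (see [1]), which obstructs the usual search for critical points in a region of well separated configurations.

We work with energy levels instead. We construct two families of configurations:

- The spikes move freely on concentric spheres whose signs alternate. Only spikes of equal sign can meet, so the energy drops on the boundary of this family.
- The spikes are the vertices of a tree with alternating signs, fixed edge directions and free edge lengths. The energy rises when an edge becomes short.

The families have complementary dimensions. Their intersection matrix is triangular with unit diagonal, and its size is at least $\mathcal N_k$. This bounds a Betti number of a pair of sublevel sets from below.

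Several ingredients come from earlier work. Comparing sublevel sets with finite-dimensional models goes back to Benci and Cerami [5]. Bartsch and Weth [4] used configuration spaces of two points to count nodal solutions, and D'Aprile and Pistoia [9] constructed nodal solutions with several peaks. Estimates that are uniform in the number of spikes appear in [15, 2]. Our two families are adapted from the orbit cycles and graph cocycles of configuration space theory [8, 21], although no result of that theory is needed. Large frequencies are excluded through the Morse index, as in [20, 7], with test functions in the spirit of [3].

Section 2 contains the energy estimates, Section 3 the linking construction, and Section 4 the compactness analysis. The theorems are proved in Section 5. We write $\|\cdot\|$ for the norm of $H^1(\mathbb R^N)$ and extend functions in $H_0^1$ by zero. Homology has $\mathbb Z_2$ coefficients, and $\Psi^a:=\{\Psi\le a\}$. Positive constants $C,c_1$ may change from line to line but never depend on $k$.

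## 2 Energy estimates

In this section we estimate $I$ near sums of spikes, uniformly in their number.

We use the following known facts [11, 14, 17]. The function $w$ is strictly decreasing in $|x|$, and
$$w+|\nabla w|\le Ce^{-|x|},\qquad w\ge C_\epsilon^{-1}e^{-(1+\epsilon)|x|}\quad\text{for every }\epsilon>0 .$$
The only eigenvalues $\mu\le p-1$ of $-\Delta\phi+\phi=\mu w^{p-2}\phi$ in $H^1(\mathbb R^N)$ are $1$ and $p-1$. Their eigenspaces are $\mathbb Rw$ and $\operatorname{span}\{\partial_jw\}$.

The decay estimates show that $K(|z|):=\int w^{p-1}w(\cdot-z)$ satisfies
$$C_\epsilon^{-1}e^{-(1+\epsilon)r}\le K(r)\le Ce^{-r}.\tag{2.1}$$
With $Z=w^{p-2}(w,\nabla w)$, the spectral information gives
$$I''(w)[\phi,\phi]+C\Big|\int\phi Z\Big|^2\ge c_1\|\phi\|^2 .\tag{2.2}$$
Moreover, the linear map $\mathsf A(\tau,z):=\int(\tau w-z\cdot\nabla w)Z$ of $\mathbb R^{N+1}$ is invertible. Both properties survive small $L^2$ perturbations of $Z$. We therefore fix $Z\in C_c^\infty(B(0,R_0);\mathbb R^{N+1})$ with these two properties.

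For $\zeta=(\tau,z)$ put $\Xi(\zeta):=\int\big((1+\tau)w(\cdot-z)-w\big)Z$. Fix $\epsilon_0\in(0,\frac12)$ such that
$$|\Xi(\zeta)-\mathsf A\zeta|\le\tfrac12|\mathsf A\zeta|\qquad\text{for }|\zeta|\le\epsilon_0.\tag{2.3}$$

A *configuration* $\xi$ consists of $k$ points $\xi_i\in\mathbb R^N$ with signs $s_i=\pm1$. It is *$\rho$-separated* if $r_{ij}:=|\xi_i-\xi_j|\ge\rho$ for $i\ne j$. For $1$-separated configurations, a volume comparison gives
$$\sum_je^{-\epsilon|x-\xi_j|}\le C_\epsilon\qquad\text{for all }x\in\mathbb R^N,\ \epsilon>0.\tag{2.4}$$
We set $w_i:=w(\cdot-\xi_i)$, $U_\xi:=\sum_is_iw_i$, and
$$F(v,\xi):=(F_i)_{i=1}^k,\qquad F_i:=s_i\int(v-U_\xi)\,Z(\cdot-\xi_i)\in\mathbb R^{N+1}.$$

**Lemma 2.1.** *There are $\sigma,\delta_0,\rho_0>0$, independent of $k$, with the following property. If $\xi$ is $\rho_0$-separated, $F(v,\xi)=0$ and $\|v-U_\xi\|\le\delta_0$, then*
$$I(v)\ge kE-\sum_{i<j}s_is_jK(r_{ij})-C\sum_{i<j}e^{-(1+\sigma)r_{ij}}+c_1\|v-U_\xi\|^2 .$$

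*Proof.* Write $U=U_\xi$ and $\phi=v-U$, and define
$$T:=|U|^p-\sum_jw_j^p-p\sum_{j\ne l}s_js_lw_j^{p-1}w_l,\qquad R:=\sum_js_jw_j^{p-1}-|U|^{p-2}U .$$
The equation for $w$ gives
$$I(U)=kE-\sum_{i<j}s_is_jK(r_{ij})-\frac1p\int T,\qquad I'(U)\phi=\int R\phi .$$

At a given point let $a=w_i$ be the largest of the values $w_j$, and let $b$ be the second largest. By (2.4), $\sum_{j\ne i}w_j^\alpha\le Cb^{\alpha-\epsilon}$ for $0<\epsilon<\alpha$. Expanding about $s_iw_i$, we obtain
$$|T|+R^2\le C\Big(a^{p-2}b^{2-2\epsilon}+a^{1-\epsilon}b^{p-1-\epsilon}+b^{p(1-\epsilon)}+a^{2p-4}b^{2-2\epsilon}+b^{(2p-2)(1-\epsilon)}\Big).$$
For small $\epsilon$ and $\sigma$, each monomial has degree at least $1+2\sigma$ in $b$ and total degree at least $2+4\sigma$. Since $b\le a\le w(0)$, the right side is at most $C(ab)^{1+2\sigma}$. Using $w_iw_j\le Ce^{-r_{ij}}$, we find
$$\int(|T|+R^2)\le C\sum_{i<j}\int(w_iw_j)^{1+2\sigma}\le C\sum_{i<j}e^{-(1+\sigma)r_{ij}}.\tag{2.5}$$

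Next take smooth functions with $\sum_{i=0}^k\chi_i^2=1$ and $\sum_i|\nabla\chi_i|^2\le C\rho_0^{-2}$, such that for $i\geq 1$ the function $\chi_i$ equals $1$ on $B(\xi_i,\rho_0/4)$ and is supported in $B(\xi_i,\rho_0/2)$. Then
$$I''(U)[\phi,\phi]=\sum_{i=0}^kI''(U)[\chi_i\phi,\chi_i\phi]-\int\phi^2\sum_{i=0}^k|\nabla\chi_i|^2 .$$
By (2.4), as $\rho_0\to\infty$ we have $U\to0$ on $\operatorname{supp}\chi_0$ and $U-s_iw_i\to0$ on $\operatorname{supp}\chi_i$, uniformly in $k$ and $i$. If $\rho_0>4R_0$, then $\int\chi_i\phi\,Z(\cdot-\xi_i)=0$ for $i\ge1$. Hence (2.2) gives $I''(U)[\phi,\phi]\ge c_1\|\phi\|^2$ for large $\rho_0$.

Finally, $U$ is bounded independently of $k$. The remainder in the second order expansion of $I(U+\phi)$ is therefore at most $\epsilon\|\phi\|^2+C_\epsilon\|\phi\|^p$ in absolute value. The conclusion follows from (2.5) and Young's inequality if $\delta_0$ is small. ∎

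For the upper bound let $d>\rho$, and put $\tilde w:=(w-w(d/3))_+$. This function vanishes outside $B(0,d/3)$, and $\|\tilde w-w\|\le Ce^{-d/4}$.

Consider a configuration $y$ of $k$ points with amplitudes $t_i\in(\frac14,2)$. We call $(y,t)$ *admissible* if all mutual distances exceed $\rho/2$ and points of opposite signs are at distance at least $d$. In that case set
$$v_{y,t}:=\max_{s_i=1}t_i\tilde w(\cdot-y_i)-\max_{s_i=-1}t_i\tilde w(\cdot-y_i).$$
This function depends continuously on $(y,t)$ in $H^1(\mathbb R^N)$.

**Lemma 2.2.** *For every large $\rho$ there is $\eta_1>0$ such that, for all large $d$ and all admissible $(y,t)$,*
$$I(v_{y,t})\le kE+Cke^{-d/4}.$$
*The right side can be lowered by $\eta_1$ if some $t_i\notin[\frac12,\frac32]$, or if two points of $y$ are at distance less than $\rho$.*

*Proof.* Put $v_i=t_i\tilde w(\cdot-y_i)$. Partition $\mathbb R^N$ into measurable sets $D_i$ on which $v_i=\max_jv_j$. Spikes of opposite signs have disjoint supports, so $v_{y,t}=s_iv_i$ on $D_i$, and the gradients agree almost everywhere on $D_i$.

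At a point outside $D_i$ we have $v_i=\min\{v_i,v_j\}\le2w(\rho/4)$ for some $j\ne i$. For large $\rho$, the energy density of $v_i$ at that point is thus at least $v_i^2/4$. Hence
$$I(v_{y,t})\le\sum_iI(v_i)-\frac14\sum_i\int_{\mathbb R^N\setminus D_i}v_i^2 .$$

Now $I(v_i)\le I(t_iw)+Ce^{-d/4}$, and $t\mapsto I(tw)$ has the strict maximum $E$ at $t=1$. This proves the bound and the assertion about amplitudes.

If $|y_i-y_j|<\rho$ and $d$ is large, then $v_i,v_j\ge\frac18w(\rho/2+1)$ on the unit ball about the midpoint of $y_i$ and $y_j$. Every point of this ball lies outside $D_i$ or outside $D_j$. The last sum is then bounded below by a positive constant depending only on $\rho$. ∎

**Lemma 2.3.** *There is $\delta\in(0,\delta_0]$ with $\delta<\frac12\|w\|_{L^2(B(0,1))}$ such that the following holds for all large $\rho$. Let $\xi$ be $\rho$-separated, let $(y,t)$ be admissible, and suppose $\|v_{y,t}-U_\xi\|\le\delta$. Then the points of $y$ can be labelled so that, for every $i$, the points $y_i$ and $\xi_i$ have the same sign and $|(t_i-1,\,y_i-\xi_i)|<\epsilon_0$.*

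*Proof.* Fix $i$, and let $y_j$ be a point of $y$ nearest to $\xi_i$. All other points of $y$ are at distance at least $\rho/4$ from $\xi_i$. On $B(\xi_i,1)$ we therefore have, uniformly as $\rho\to\infty$,
$$U_\xi=s_iw_i+o(1),\qquad v_{y,t}=\pm t_jw(\cdot-y_j)+o(1),$$
where $\pm$ is the sign of $y_j$.

For $t\in[\frac14,2]$, the quantity $\|\pm tw(\cdot-z)-w\|_{L^2(B(0,1))}$ vanishes only for the plus sign with $t=1$ and $z=0$. It has a positive limit as $|z|\to\infty$. So for small $\delta$ and large $\rho$, the point $y_j$ has sign $s_i$ and satisfies the required inequality.

The map $i\mapsto j$ is injective because $\xi$ is separated. It is bijective because both configurations have $k$ points. ∎

## 3 Linking geometry

We now build the two families and show that they force a large homology group.

Assume $B(0,r_0)\subset\Omega$. For large $k$ put
$$L:=\lambda_k^{1/2},\qquad d:=4\lceil5\log L\rceil,\qquad h:=d\Big\lfloor\frac1d\min\Big\{\frac k2,\frac{r_0L}{8d}\Big\}\Big\rfloor .$$
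Since $k$ is a constant multiple of $L^{2-2\theta}$, for large $k$ we have
$$h\ge c_1\min\Big\{k,\frac{k^\gamma}{\log k}\Big\},\qquad \frac{h^2}d\ge k,\qquad(2h+1)d\le\frac{r_0L}2,\qquad e^{-d/4}\le L^{-5}.\tag{3.1}$$

Let $\mathcal J$ be the set of integers in $[1,h]$ that are divisible by $4$ but not by $d$. Let $\mathcal F$ be the family of subsets of $\mathcal J$ with $\lfloor|\mathcal J|/2\rfloor$ elements. Since $|\mathcal J|\ge h/5$, for large $k$ we have
$$|\mathcal F|\ge e^{h/10}.\tag{3.2}$$

To each $S\in\mathcal F$ we associate a rooted tree, called a *comb*. Its edges, oriented away from the root, have prescribed directions among $\pm\mathbf e_1,\pm\mathbf e_2$. It consists of:

- a *spine* with vertices $0,1,\dots,h$, directed along $\mathbf e_1$, whose vertex $0$ is the root;
- three further edges at the root, with directions $-\mathbf e_1$, $\mathbf e_2$ and $-\mathbf e_2$;
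- a *short tooth* at each spine vertex $j\in S$, namely one edge with direction $\mathbf e_2$;
- a *long tooth* at each spine vertex $j\in\{d,2d,\dots,h\}$, namely a path of $l_j$ edges with direction $\mathbf e_2$.

The integers $l_j\in[0,h]$ are chosen independently of $S$, so that the comb has exactly $k$ vertices. This is possible because $h+4+|S|\le k\le h^2/d$.

The *depth* of a vertex is its graph distance from the root, and is at most $2h$. A vertex of depth $j$ receives the sign $(-1)^j$. The root is the only vertex with four neighbours.

Put $D:=\operatorname{diam}(L\Omega)+2$ and
$$P:=[-D,D]^N\times[\rho,D]^{k-1}.$$
A point $\pi\in P$ specifies the position of the root and the lengths of the edges. It therefore determines a configuration $\xi^S(\pi)$, indexed by the vertices. We write $i\sim j$ for adjacent vertices, and call the directions $\mathbf e_1$ and $\mathbf e_2$ horizontal and vertical.

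**Lemma 3.1.** *Any two points of $\xi=\xi^S(\pi)$ are at least as far apart as the length of the shortest edge. If $\rho$ is large, $F(v,\xi)=0$ and $\|v-U_\xi\|\le\delta$, then*
$$I(v)\ge kE+\frac12\sum_{i\sim j}K(r_{ij})+c_1\|v-U_\xi\|^2-Ck^2e^{-d},$$
*where the sum runs over the edges.*

*Proof.* Let $\bar r_i$ be the least length of an edge having an endpoint within graph distance $2$ of $i$. For distinct non-adjacent vertices $i,j$ there are four cases.

1. Both lie on the horizontal line, or on the same vertical line. Then $r_{ij}\ge2\bar r_i$.
2. One lies on the horizontal line and case 1 does not occur. The horizontal separation is at least the length of an edge at that vertex. The vertical separation is at least the length of an edge at the other. So $r_{ij}\ge\sqrt2\min\{\bar r_i,\bar r_j\}$.
3. Both lie off the horizontal line, on different vertical lines, and one of them, say $i$, is adjacent to the spine. Vertical lines are at least four spine edges apart, so $r_{ij}\ge2\bar r_i$.
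4. Otherwise they lie on different long teeth. They are then separated by at least $d$ spine edges, so $r_{ij}\ge d$.

The first assertion follows from these cases.

In cases 1–3, one of the two vertices, say $i$, satisfies $r_{ij}\ge\sqrt2\,\bar r_i$. Since $\frac9{10}\sqrt2>\frac65$, this gives $e^{-r_{ij}}\le e^{-6\bar r_i/5}e^{-r_{ij}/10}$. We sum over $j$ using (2.4). Each edge enters the definition of $\bar r_i$ for a bounded number of vertices $i$, so
$$\sum_{i<j,\ i\not\sim j}e^{-r_{ij}}\le C\sum_{i\sim j}e^{-6r_{ij}/5}+k^2e^{-d}.$$

Adjacent vertices have opposite signs. By (2.1), for large $\rho$,
$$K(r)-Ce^{-(1+\sigma)r}-Ce^{-6r/5}\ge\tfrac12K(r)\qquad\text{for }r\ge\rho .$$
The estimate now follows from Lemma 2.1. ∎

We now fix $\rho$, independently of $k$, so that the preceding lemmas hold. We also require $\|U_\xi\|_{L^2(B(\xi_i,1))}>\delta$ for all $i$ and all $\rho$-separated $\xi$.

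Let $m_j(S)$ be the number of vertices of depth $j$ in the comb of $S$. Then
$$m_0=1,\qquad m_1=4,\qquad m_j(S)=m_j^0+\mathbf 1_{\{j-1\in S\}},\tag{3.3}$$
with $m_j^0$ independent of $S$.

Let $Y_S$ be the set of *unordered* configurations having exactly $m_j(S)$ points on the sphere $\{|x|=jd\}$ for every $j\ge0$, all with sign $(-1)^j$. It is a manifold of dimension $(N-1)(k-1)$. Put $\operatorname{wt}(S):=\sum_{j\in S}j$.

**Lemma 3.2.** *Suppose that the points of $\xi^{S'}(\pi)$ can be matched bijectively with those of some $y\in Y_S$, so that matched points have the same sign and are at distance less than $1$. Then $\operatorname{wt}(S')\le\operatorname{wt}(S)$. If equality holds, then $S'=S$, and every vertex of depth $j$ is matched with a point of the $j$-th sphere.*

*Proof.* Let $j(i)$ be the index of the sphere assigned to the vertex $i$. Adjacent vertices have opposite signs, so they are assigned to different spheres. Hence every edge is longer than $d-2$.

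We first show that the root is matched with the origin. The ball $B=B(0,3d/2)$ contains exactly five vertices, one positive and four negative. The vertical lines of the comb are more than $4(d-2)>3d$ apart. So these five vertices lie on the horizontal line and at most one vertical line.

On each of these lines the vertices form a path with alternating signs, and those in $B$ are consecutive. A line therefore carries at most two of the four negative vertices, and it carries two only if both are adjacent to the positive one. Thus the positive vertex has four neighbours, and it is the root.

Denoting the position of the root by $\xi_0$, we get $\big||\xi_i-\xi_0|-j(i)d\big|<2$ for every $i$. The distance from $\xi_0$ increases along every oriented edge. Hence $j(i)$ increases strictly along every oriented edge, and $j(i)\ge\operatorname{depth}(i)$.

Summing over $i$ gives $\sum_jjm_j(S)\ge\sum_jjm_j(S')$. By (3.3) and $|S|=|S'|$, this says $\operatorname{wt}(S)\ge\operatorname{wt}(S')$. Equality forces $j(i)=\operatorname{depth}(i)$ for all $i$. Then $m_j(S)=m_j(S')$ for all $j$, and so $S=S'$. ∎

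We transfer both families to $X$. For $\lambda>0$ let $\mathcal T_\lambda v:=\lambda^{1/(p-2)}v(\sqrt\lambda\,\cdot)$. If $u=\mathcal T_\lambda v\in H^1_0(\Omega)$, then
$$\Phi(\lambda,u)=\lambda^\theta I(v)-\frac{c\lambda}2-\int_\Omega G(x,u),\qquad\int_\Omega u^2=\lambda^{\theta-1}\int v^2.\tag{3.4}$$
The definitions of $\lambda_k$ and $\mathcal E_k$ give
$$kE\lambda^\theta-\frac{c\lambda}2=\frac{c\lambda_k}2\Big(\frac{s^\theta}\theta-s\Big),\qquad s=\frac\lambda{\lambda_k}.\tag{3.5}$$
This function has the strict maximum $\mathcal E_k$ at $s=1$.

Let $M_S$ be the set of triples $(\lambda,y,t)$ with $\lambda\in(\lambda_k/4,4\lambda_k)$, $y\in Y_S$ and $(y,t)$ admissible, where one amplitude is attached to each point of $y$. It is a manifold without boundary, of dimension
$$n:=1+(N-1)(k-1)+k=N(k-1)+2 .$$
Let $M_S^0$ be the compact subset on which $\lambda\in[\lambda_k/2,2\lambda_k]$, all $t_i\in[\frac12,\frac32]$, and $y$ is $\rho$-separated. By (3.1), the formula
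$$\Gamma_S(\lambda,y,t):=(\lambda,\mathcal T_\lambda v_{y,t})$$
defines a continuous map $\Gamma_S:M_S\to X$.

For $(\lambda,u,\pi)\in X\times P$ write $v=\mathcal T_{\lambda_k}^{-1}u$, and define
$$\Theta_S:=\big(\lambda-\lambda_k,\ F(v,\xi^S(\pi))\big)\in\mathbb R^\nu,\qquad\Delta_S:=\|v-U_{\xi^S(\pi)}\|,$$
$$\mathcal B_S:=\{\Theta_S=0,\ \Delta_S\le\delta\}\subset X\times P .$$
Here $\nu:=1+k(N+1)=n+\dim P$.

**Lemma 3.3.** *There are $\beta,\eta>0$ such that, for all large $k$ and all $S\in\mathcal F$:*

- *(i) $\Phi\le\mathcal E_k+\beta$ on $\Gamma_S(M_S)$, and $\Phi\le\mathcal E_k-\eta\lambda_k^\theta$ on $\Gamma_S(M_S\setminus M_S^0)$.*
- *(ii) If $(\lambda,u,\pi)\in\mathcal B_S$, then $\Phi(\lambda,u)\ge\mathcal E_k-\beta$. If in addition $\pi\in\partial P$ or $\Delta_S=\delta$, then $\Phi(\lambda,u)\ge\mathcal E_k+\eta\lambda_k^\theta$.*

*Proof.* For both families $\int v^2\le Ck$; for $\mathcal B_S$ this uses (2.4). Since $k\lambda_k^{\theta-1}$ is constant, (3.4) gives $\int_\Omega u^2\le C$. By $(g)$, it follows that $|\int_\Omega G(x,u)|\le C$. Also, by (3.1),
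$$\lambda_k^\theta\big(ke^{-d/4}+k^2e^{-d}\big)\to0 .$$

Assertion (i) now follows from Lemma 2.2, (3.4) and (3.5). When $\lambda\notin[\lambda_k/2,2\lambda_k]$, the drop in (3.5) is at least $c_1\lambda_k$.

Assertion (ii) follows from Lemma 3.1, except possibly on the faces of $P$ where some coordinate equals $\pm D$. On such a face, some ball $B(\xi_i,1)$ is disjoint from $L\Omega$. Since $v$ vanishes on that ball, $\Delta_S>\delta$. So $\mathcal B_S$ does not meet these faces. ∎

**Proposition 3.4.** *Let $k$ be large. Let $\Psi:X\to\mathbb R$ be continuous, with $|\Psi-\Phi|\le1$ on $\{\lambda\le4\lambda_k\}$. If*
$$a\in(\mathcal E_k-\beta-2,\ \mathcal E_k-\beta-1),\qquad b\in(\mathcal E_k+\beta+1,\ \mathcal E_k+\beta+2),$$
*then $\dim H_n(\Psi^b,\Psi^a)\ge|\mathcal F|$.*

*Proof.* *Step 1: homology classes.* By Lemma 3.3(i), $\Gamma_S$ maps the pair $(M_S,M_S\setminus M_S^0)$ into $(\Psi^b,\Psi^a)$. Let $\alpha_S\in H_n(\Psi^b,\Psi^a)$ be the image of the mod $2$ fundamental class of $M_S$ along $M_S^0$.

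*Step 2: linear forms.* Fix $S'\in\mathcal F$, and put
$$W:=\Psi^b\times P,\qquad\mathcal B:=\mathcal B_{S'}\cap W,\qquad\mathcal O:=W\cap\{\Delta_{S'}<\delta\}.$$
The set $\mathcal B$ is closed in $W$, and $\mathcal O$ is open in $W$. By Lemma 3.3(ii), $\mathcal B$ lies in $\mathcal O$ and does not meet $(\Psi^a\times P)\cup(\Psi^b\times\partial P)$.

The cross product with the fundamental class of $(P,\partial P)$, followed by excision and by $\Theta_{S'}$, therefore defines a linear form
$$\iota_{S'}:H_n(\Psi^b,\Psi^a)\to H_\nu(W,W\setminus\mathcal B)\cong H_\nu(\mathcal O,\mathcal O\setminus\mathcal B)\to H_\nu(\mathbb R^\nu,\mathbb R^\nu\setminus\{0\})=\mathbb Z_2 .$$
By naturality, $\iota_{S'}(\alpha_S)$ is the mod $2$ Brouwer degree at $0$ of the map $\Theta:=\Theta_{S'}\circ(\Gamma_S\times\mathrm{id})$ on the open set
$$\mathcal O':=(\Gamma_S\times\mathrm{id})^{-1}(\mathcal O)\cap(M_S\times\operatorname{int}P).$$
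The zeros of $\Theta$ in $\mathcal O'$ form a compact subset of $M_S^0\times\operatorname{int}P$.

At any such zero, $\lambda=\lambda_k$ and $\|v_{y,t}-U_{\xi^{S'}(\pi)}\|<\delta$. Lemmas 2.3 and 3.2 then show that
$$\iota_{S'}(\alpha_S)=0\qquad\text{if }S'\ne S\text{ and }\operatorname{wt}(S')\ge\operatorname{wt}(S).\tag{3.6}$$

*Step 3: the diagonal entries.* Let $S'=S$ and $\xi=\xi^S(\pi)$. Let $\mathcal U$ be the open set of those $(y,t,\pi)$ for which each vertex $i$ of depth $j$ is matched with a point $y_i$ of the $j$-th sphere, in such a way that
$$\zeta_i:=(t_i-1,\,z_i),\qquad z_i:=y_i-\xi_i,$$
satisfies $|\zeta_i|<\epsilon_0$. By Lemmas 2.3 and 3.2, all zeros of $\Theta$ in $\mathcal O'$ lie in $\{\lambda_k\}\times\mathcal U$.

We claim that $(\zeta_i)_i$ is a homeomorphism from $\mathcal U$ onto the product of $k$ open balls of radius $\epsilon_0$ in $\mathbb R^{N+1}$. Given the $\zeta_i$, the root must be at $\xi_0=-z_0$. Suppose that $i$ has depth $j$, and that its parent $i'$ has already been placed. Let $\mathbf e$ be the direction of the edge from $i'$ to $i$. Then $|\xi_{i'}+z_i|<(j-1)d+2$, so the equation
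$$|\xi_{i'}+z_i+r\mathbf e|=jd$$
has exactly one positive solution $r$. This solution depends continuously on the data, and $d-2<r<2jd<D$.

By induction we obtain a unique $\pi\in\operatorname{int}P$. By Lemma 3.1, $\xi$ is $(d-2)$-separated. Hence $y$ is $(d-4)$-separated and $(y,t)$ is admissible. This proves the claim.

On $\mathcal U$ the spikes of $v_{y,t}$ have disjoint supports, and only the $i$-th one meets $B(\xi_i,R_0)$. Together with (2.4), this gives
$$F_i(v_{y,t},\xi)=\Xi(\zeta_i)+O(e^{-d/4}),\qquad\|v_{y,t}-U_\xi\|\le C\sum_i|\zeta_i|+Cke^{-d/4},\tag{3.7}$$
uniformly in $i$ and $k$.

By (2.3) and (3.7), every zero of the linear homotopy from $F(v_{y,t},\xi)$ to $(\mathsf A\zeta_i)_i$ satisfies $\max_i|\zeta_i|\le Ce^{-d/4}$. These zeros thus stay in a compact subset of $\mathcal U$. Moreover, every zero of $F$ in $\mathcal U$ satisfies $\|v_{y,t}-U_\xi\|\le Cke^{-d/4}<\delta$.

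It follows that $\Theta$ has the same zeros in $\mathcal O'$ as in $(\lambda_k/4,4\lambda_k)\times\mathcal U$, so we may compute its degree on the latter set. There we first deform $\lambda$ linearly to $\lambda_k$ in the second component of $\Theta$, which does not change the zero set. We then apply the homotopy above. The resulting map $(\lambda-\lambda_k,(\mathsf A\zeta_i)_i)$ has degree one mod $2$. Hence
$$\iota_S(\alpha_S)=1.\tag{3.8}$$

*Step 4: independence.* Given a nonempty sum of distinct classes $\alpha_S$, choose $S'$ of largest weight among the sets that occur. By (3.6) and (3.8), $\iota_{S'}$ takes the value $1$ on this sum. So the classes $\alpha_S$ are linearly independent. ∎

## 4 Compactness analysis

Palais–Smale sequences of $\Phi$ may have $\lambda\to+\infty$. We remove this possibility by a truncation, and show that the critical points it creates have large Morse index.

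Fix $k$ and put $C_0:=\beta+3$. For $\Lambda\ge4\lambda_k$ choose a smooth function $\ell$ with $0\le\ell'\le1$, such that $\ell(\lambda)=\lambda$ for $\lambda\le\Lambda$ and $\ell'=0$ on $[\Lambda+2,\infty)$. Define
$$\Phi_\Lambda(\lambda,u):=J(u)+\frac{\ell(\lambda)}2\int_\Omega u^2-\frac{c\lambda}2 .$$
Its gradient is a $C^1$ compact perturbation of the identity of $X$. By $(g)$ and Young's inequality,
$$\Phi_\Lambda-\tfrac12\,\partial_u\Phi_\Lambda[u]\ \ge\ c_1\int_\Omega|u|^p-\frac{c\lambda}2-C.\tag{4.1}$$

**Lemma 4.1.** *$\Phi_\Lambda$ satisfies the Palais–Smale condition.*

*Proof.* In this proof the constants may depend on $\Lambda$ and on the sequence. Along a Palais–Smale sequence we have $\ell'(\lambda)\int_\Omega u^2\to c$. So eventually $\lambda\le\Lambda+2$, and $\int_\Omega u^2\le2c$ whenever $\lambda\le0$.

By (4.1), $\int_\Omega|u|^p+|\lambda|\le C(1+\|u\|)$. Therefore
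$$\int_\Omega|\nabla u|^2=\partial_u\Phi_\Lambda[u]-\ell(\lambda)\int_\Omega u^2+\int_\Omega\big(|u|^p+g(x,u)u\big)\le C(1+\|u\|).$$
The sequence is thus bounded. The form of the gradient then yields a convergent subsequence. ∎

**Lemma 4.2.** *If $\Lambda$ is large enough, every critical point $(\lambda,u)$ of $\Phi_\Lambda$ with $\lambda\ge\Lambda$ and $\Phi_\Lambda(\lambda,u)\le\mathcal E_k+C_0$ has Morse index greater than $n$.*

*Proof.* Suppose that the Morse index is at most $n$. The function $u$ solves (1.1) with frequency $\mu:=\ell(\lambda)\ge\Lambda$. Since $\ell'(\lambda)\int_\Omega u^2=c$, we have $\int_\Omega u^2\ge c$ and $\lambda\le\Lambda+2$. For $\Lambda\ge\mathcal E_k+C_0$, inequality (4.1) gives
$$\int_\Omega|u|^p\le C\mu.\tag{4.2}$$
The quadratic form
$$Q(\phi):=\int_\Omega|\nabla\phi|^2+\big(\mu-(p-1)|u|^{p-2}-\partial_tg(x,u)\big)\phi^2$$
is a restriction of the Hessian, so its index is at most $n$.

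Choose $\chi\in C_c^\infty((-1,1)^N)$ with $\sum_{\alpha\in\mathbb Z^N}\chi(\cdot-\alpha)^2=1$. For $R>1$ put $\chi_\alpha(x):=\chi(\sqrt\mu\,x/R-\alpha)$. Call $\alpha$ *bad* if $Q(u\chi_\alpha)<0$, and *good* otherwise. Distinct indices that are congruent mod $2$ give disjoint supports. Hence at most $2^Nn$ indices are bad.

Testing the equation with $u\chi_\alpha^2$ gives
$$\int_\Omega|\nabla(u\chi_\alpha)|^2+\mu\int_\Omega u^2\chi_\alpha^2=\int_\Omega u^2|\nabla\chi_\alpha|^2+\int_\Omega\big(|u|^p+gu\big)\chi_\alpha^2,$$
and consequently
$$Q(u\chi_\alpha)=\int_\Omega u^2|\nabla\chi_\alpha|^2-(p-2)\int_\Omega|u|^p\chi_\alpha^2+\int_\Omega\big(gu-u^2\partial_tg\big)\chi_\alpha^2 .$$
For good $\alpha$, the second identity bounds $\int_\Omega|u|^p\chi_\alpha^2$. Inserting this bound in the first, we get
$$\mu\int_\Omega u^2\chi_\alpha^2\le C\int_\Omega u^2|\nabla\chi_\alpha|^2+C\int_\Omega(1+u^2)\chi_\alpha^2 .$$
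We sum over the good indices and use $\int_\Omega u^2\ge c$. For a fixed large $R$ and all large $\mu$,
$$\sum_{\alpha\ \mathrm{good}}\int_\Omega u^2\chi_\alpha^2\le C\Big(\frac1{R^2}+\frac1\mu\Big)\int_\Omega u^2\le\frac12\int_\Omega u^2 .$$

At least half of the mass therefore lies in the bad cubes, whose total measure is at most $Cn\mu^{-N/2}$. Hölder's inequality and (4.2) give
$$\frac c2\le C\mu^{2/p}\big(n\mu^{-N/2}\big)^{1-2/p}=Cn^{1-2/p}\,\mu^{\frac{4-N(p-2)}{2p}} .$$
The last exponent is negative because $p>2_*$. This is impossible for large $\Lambda$. ∎

## 5 Proof of Theorems 1.1 and 1.2

We now combine Proposition 3.4 with the Morse inequalities. The critical points of large index are first made nondegenerate by a perturbation of Marino–Prodi type [16].

*Proof of Theorem 1.1.* Fix a large $k$, and take $\Lambda$ as in Lemma 4.2. We may assume that all elements of $\Sigma_k$ are isolated, since otherwise there is nothing to prove.

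Let $\mathcal K$ be the set of critical points of $\Phi_\Lambda$ with $|\Phi_\Lambda-\mathcal E_k|\le C_0$. It is compact by Lemma 4.1. Let $\mathcal K_0\subset\mathcal K$ consist of the points with Morse index at most $n$. This set is closed, because the index is lower semicontinuous.

By Lemma 4.2, $\lambda<\Lambda$ on $\mathcal K_0$. Hence $\Phi_\Lambda=\Phi$ near $\mathcal K_0$, and $\mathcal K_0\subset\Sigma_k$. It follows that $\mathcal K_0$ is finite and that $\mathcal K_1:=\mathcal K\setminus\mathcal K_0$ is compact.

Choose a smooth function $\chi$ on $X$ with bounded support and bounded derivatives up to order two. We require $\chi=0$ on a neighbourhood $W_0$ of $\mathcal K_0$, and $\chi=1$ on a neighbourhood $W_1$ of $\mathcal K_1$. Shrinking $W_1$, we may assume that $\Phi_\Lambda''$ has index greater than $n$ at every point of $W_1$. By Lemma 4.1, $\|\nabla\Phi_\Lambda\|$ is bounded away from zero on
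$$\{|\Phi_\Lambda-\mathcal E_k|\le C_0\}\setminus(W_0\cup W_1).$$

The map $\nabla\Phi_\Lambda$ is $C^1$ and Fredholm of index zero. By the Sard–Smale theorem [22], it has arbitrarily small regular values $\omega\in X$. Put
$$\Psi(z):=\Phi_\Lambda(z)-\chi(z)\langle\omega,z\rangle .$$
For small $\omega$ we have $|\Psi-\Phi_\Lambda|<1$, and Palais–Smale sequences of $\Psi$ in $\{|\Psi-\mathcal E_k|\le\beta+2\}$ eventually lie in $W_0\cup W_1$. On these sets $\nabla\Psi$ equals $\nabla\Phi_\Lambda$ and $\nabla\Phi_\Lambda-\omega$ respectively. So $\Psi$ satisfies the Palais–Smale condition in this range of levels.

Each critical point of $\Psi$ in this range either belongs to $\mathcal K_0$, or is nondegenerate with index greater than $n$. In particular, there are finitely many of them. We can therefore choose regular values $a,b$ as in Proposition 3.4.

The Morse inequalities [6, Chapter I] bound $\dim H_n(\Psi^b,\Psi^a)$ by the sum of $\dim C_n(\Psi,z)$ over the critical points with $a<\Psi(z)<b$. A nondegenerate critical point has $\dim C_n=1$ if its index is $n$, and $C_n=0$ otherwise. By (3.2) and Proposition 3.4,
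$$e^{h/10}\le|\mathcal F|\le\dim H_n(\Psi^b,\Psi^a)\le\sum_{z\in\mathcal K_0}\dim C_n(\Phi,z).$$
In view of (3.1), this proves the first assertion.

If all elements of $\Sigma_k$ are nondegenerate, the last sum counts points whose index for $\Phi$ is $n$. Their index for $J|_{\mathcal S_c}$ is $n-1=N(k-1)+1$. ∎

*Proof of Theorem 1.2.* Let $\Phi_V:=\Phi+\frac12\int_\Omega Vu^2$, and consider the $C^1$ map
$$\mathcal G:C(\overline\Omega)\times X\to X,\qquad\mathcal G(V,z):=\nabla\Phi_V(z).$$
Its derivative in $z$ is self-adjoint and Fredholm of index zero. We claim that the full derivative $D\mathcal G$ is onto at every zero $(V,\lambda,u)$.

The range of $D\mathcal G$ is closed, since it contains a closed subspace of finite codimension. Let $(\mu,\phi)\in X$ be orthogonal to this range. Variations of $V$ give $u\phi=0$. Variations of $z$ give
$$-\Delta\phi+\big(\lambda+V-(p-1)|u|^{p-2}-\partial_tg(x,u)\big)\phi+\mu u=0 .$$
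By interior regularity $u$ is continuous in $\Omega$, and $u\not\equiv0$ because $c>0$. On the nonempty open set $\{u\ne0\}$ we have $\phi=0$, and hence $\mu=0$. Since $\Omega$ is connected, unique continuation gives $\phi\equiv0$. This proves the claim.

Thus $\mathcal G^{-1}(0)$ is a separable $C^1$ Banach manifold, and its projection to $C(\overline\Omega)$ is Fredholm of index zero. By the Sard–Smale theorem, the regular values of this projection form a residual set. For such $V$, every critical point of $\Phi_V$ is nondegenerate. The function $g(x,t)-V(x)t$ satisfies $(g)$, so Theorem 1.1 completes the proof. ∎
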